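\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\C}{\mathbf C}
\newcommand{\Sn}{\mathbf S^2_n}
\newcommand{\eps}{\varepsilon}
\newcommand{\cV}{\mathcal V}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The diameter of a typical cell in gravitational allocation\\ on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gravitational allocation divides a sphere of area $n$ into $n$ cells of area $1$, one for each of $n$ independent uniform points. Holden, Peres and Zhai showed that mass travels a distance of order $\sqrt{\log n}$, and asked for the law of the diameter of a cell. We prove that the diameter is of order $(\log n)^{17/2}$ and identify its limit law. A typical cell has a thin filament, which continues until it meets a pair of points whose force field has an almost double zero. We also solve their problem on matching by mutual attraction. If red and blue points attract each other and annihilate on contact, then the survivors stay exactly uniform, and the resulting matching has optimal length up to a constant factor.
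\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sn\subset\mathbf R^3$ be the sphere of area $n$, and let $\mathcal L$ consist of $n$ independent uniform points of $\Sn$, which we call \emph{stars}. They create the potential
\[
U(x)=\sum_{z\in\mathcal L}\log|x-z| .
\]
The \emph{cell} $B(z)$ of a star $z$ is the set of points carried to $z$ by the flow $\dot x=-\nabla U(x)$ on the sphere. Every cell has area $1$, and the partition into cells is called \emph{gravitational allocation}.

Holden, Peres and Zhai \cite{HPZ} proved that the mean distance from a point to its star is of order $\sqrt{\log n}$, which is the best possible for any fair allocation. They also proved that a typical cell has diameter at least of this order. Their first open problem asks for the law of this diameter. Their second asks for an analysis of the matching obtained when two sets of points attract each other.

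\subsection{Statement of main results}

The limit law involves one constant. Let $\cV$ be the Lebesgue measure of the set of $(\xi_0,\lambda)\in\C^2$ for which the solution of
\begin{equation}\label{eq:model}
\dot\xi=\bar\xi^{\,2}-\xi+\lambda,\qquad \xi(0)=\xi_0,
\end{equation}
is bounded for positive times. We will see that $0<\cV<\infty$.

\begin{theorem}\label{thm:main}
Let $z$ be a uniformly chosen star, and let $\mathcal E_1,\mathcal E_2$ be independent exponential variables of mean $1$. As $n\to\infty$,
\[
\frac{\operatorname{diam}B(z)}{(\log n)^{17/2}}\ \longrightarrow\ \frac{3\pi^{3/2}}{128\,\cV}\;\mathcal E_1^{17/2}\,\mathcal E_2\qquad\text{in distribution.}
\]
\end{theorem}

Thus the diameter of a cell is of the order of the seventeenth power of the distance travelled by most of its mass. The variable $\mathcal E_1$ records the strength of the field that distant stars create at $z$. The variable $\mathcal E_2$ is the waiting time for a rare local event.

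For the second result, take $n$ red points $a_i$ and $n$ blue points $b_j$, all independent and uniform on $\Sn$. Let them move by the negative gradient flow of $\sum_{i,j}\log|a_i-b_j|$. When a red and a blue point collide, match them and remove both.

\begin{theorem}\label{thm:match}
Almost surely all points are matched in finite time, one pair at a time. At the moment when the number of pairs drops to $k$, the $2k$ survivors are independent and uniform. The expected total length of the $2n$ trajectories is $(\frac12+o(1))\,n\sqrt{\log n}$.
\end{theorem}

In particular, the mean initial distance between matched points is $O(\sqrt{\log n})$, which is the optimal order \cite{AKT,HPZ}. The two problems in \cite{HPZ} also mention the largest diameter among all cells, and a variant in which equal colors repel. We do not settle these; see Section~\ref{sec:open}.

\subsection{Related work on allocations}

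Nazarov, Sodin and Volberg \cite{NSV} studied the gradient flow allocation to the zeros of the Gaussian entire function. Chatterjee, Peled, Peres and Romik \cite{CPPR1,CPPR2} treated Poisson points in dimension at least three. In those models a typical cell has diameter of order one, and long filaments are large deviations. For uniform points in two dimensions the force diverges with $n$, and Theorem~\ref{thm:main} shows that long filaments become typical. The only earlier result on the diameter that we know in this setting is the lower bound in \cite{HPZ}.

Our use of Liouville's theorem and of stereographic projection follows \cite{CPPR1,HPZ}. Prescribing moments of a group of stars in order to control its force is related to the cubature constructions of \cite{CPPR2}. Equation \eqref{eq:model} is a gradient flow for the elliptic umbilic of singularity theory, and the extra critical points created by two point masses are familiar from gravitational lensing \cite{PLW}.

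\subsection{Matchings: Proof of Theorem \ref{thm:match} and related works}

\begin{proof}[Proof of Theorem \ref{thm:match}]
Consider $k$ pairs on $\Sn$. Let $M_k$ be the set of configurations in which no red point equals a blue point, and let $\tau$ be the lifetime of the flow $X_t$ in $M_k$. Away from $z$, the Laplacian of $\log|x-z|$ is $-2\pi/n$. Hence the flow has constant divergence $r_k=4\pi k^2/n$.

The backward flow exists for all times, because it increases $\sum\log|a_i-b_j|$, whose superlevel sets are compact in $M_k$. So the time $t$ map is a diffeomorphism from $\{\tau>t\}$ onto $M_k$, with Jacobian $e^{r_kt}$. For uniform $X_0$ this gives
\begin{equation}\label{eq:qs}
\P(\tau>t,\ X_t\in A)=e^{-r_kt}\,\P(X_0\in A).
\end{equation}

Let $0\le F\le1$ be a continuous function of $k-1$ pairs. Let $Z$ be the value of $F$ at the survivors if the flow ends with the collision of exactly one pair, and let $Z=0$ otherwise. Since $Z$ is constant along the flow, \eqref{eq:qs} gives
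\[
\E Z=\E[Z;\tau\le t]\,/\,(1-e^{-r_kt}).
\]
Fix $\eta>0$. Suppose that $|a_i-b_j|^2\le(4-\eta)t$ and that all other red--blue distances exceed $\eta$. As $t\to0$, the derivative of $|a_i-b_j|^2$ is $-4+o(1)$, while the other points have bounded speed. So this pair collides before time $t$, and the others move by $O(t)$. There are $k^2$ choices of $(i,j)$, and the condition on $|a_i-b_j|$ has probability $\pi(4-\eta)t/n$.

Letting $t\to0$ and then $\eta\to0$, we find that $\E Z$ is at least the uniform average of $F$. Apply this to $1$, $F$ and $1-F$. It follows that almost surely a single pair collides, and that the survivors are uniform. The first two assertions follow by induction.

Let $F_k$ be the force exerted on a fixed point by $k$ uniform points. By \eqref{eq:qs}, the expected total length is $\sum_{k\le n}2k\,\E|F_k|/r_k$. Points within distance $\sqrt{n/k}$ contribute $O(\sqrt{k/n})$ to $\E|F_k|$. The other contributions are isotropic and bounded by $\sqrt{k/n}$, and their total second moment is $(\pi+o(1))(k/n)\log k$ as $k\to\infty$. The central limit theorem gives $\E|F_k|\sim\frac\pi2\sqrt{(k/n)\log k}$. Summing over $k$ completes the proof.
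\end{proof}

Optimal matchings are by now well understood. The exact first-order asymptotics on the flat torus were recently found in \cite{AGGT}. The online matching of \cite{HPZ} also keeps the unmatched points uniform, by using a fresh arrival at each step; see \cite{GGPW,FK} for general metric spaces. In Theorem~\ref{thm:match} uniformity persists although all points move at once. Its possible loss was the obstacle pointed out in \cite{HPZ}.

\subsection{Proof outline for Theorem \ref{thm:main} and a heuristic picture}

A cell is the union of the curves that ascend the potential from its star. Near a typical star, the distant stars create an almost constant field of size $v\approx(\pi\mathcal E_1\log n)^{1/2}$. The ascending curves follow this field, gather into a filament, and end at a local maximum.

A single star in a strong field creates only a saddle. Two stars at distance about $2/v$, placed across the field, create a double zero of the force. The negative Laplacian of $U$ turns this zero into a local maximum if the relative position of the two stars is tuned to precision $v^{-5}$. Such pairs therefore have density $v^{-10}$. Near the maximum, lengths and speeds are both of order $v^{-3}$, so it absorbs a flux of order $v^{-6}$. Upstream, where the speed is $v$, this flux occupies a width $v^{-7}$. One expects the filament to be caught at rate $v^{-10}\cdot v^{-7}$ per unit length.

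The difficulty is that the force has long range. A pair far ahead influences the whole past of the curve, and can make it pass on the other side of an earlier star. We deal with this by adding a ring of boundedly many stars around the pair, which hardly changes the law of the configuration. The ring can be adjusted so that the field outside does not depend on the position of the pair. It can also be turned so that the curve is displaced while the fields inside and outside stay the same. Both statements hold up to an arbitrarily high power of $1/v$. The curve thus enters a frozen field at a uniformly random height, and Liouville's theorem applies.

\subsection{Organization of the paper}

Section~\ref{sec:plane} reduces Theorem~\ref{thm:main} to a planar statement, and Section~\ref{sec:orbits} collects deterministic estimates. We construct the rings in Section~\ref{sec:ring} and analyze a pair of stars in Section~\ref{sec:pair}. Section~\ref{sec:rate} finds the length of one ascending curve. Section~\ref{sec:merge} shows that the whole cell follows that curve. Section~\ref{sec:open} lists open problems.

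\section{Stereographic projection}\label{sec:plane}

Write $D(x,r)$ for a disc in $\C$ and $|A|$ for area. Let $v$ be large, let $v^{19}\le R\le v^{21}$, and let $g$ be holomorphic on $D(0,R/2)$ with $|g-v|\le\log v$. Let $\omega$ consist of the origin and a unit intensity Poisson process on $D(0,R)$. Put
\[
f(x)=g(x)+\sum_{z\in\omega}\frac1{x-z},\qquad G(x)=\overline{f(x)}-\pi x,\qquad \kappa=\frac{128\pi^7\cV}{3}.
\]
We work in $\Omega=D(0,v^{18})$. All asymptotics are as $v\to\infty$, uniformly in $R$ and $g$.

An \emph{orbit} is a solution of $\dot x=G(x)$. The field $G$ is the gradient of a function $u$, which increases at rate $|G|^2$ along orbits. Each star emits flux $2\pi$, and elsewhere $\operatorname{div}G=-2\pi$. By Liouville's theorem, the flux carried by a thin tube of orbits is multiplied by $e^{-2\pi t}$ in time $t$. So, for orbits issuing from a transversal that they cross only once, the area element is $e^{-2\pi t}\,d(\text{flux})\,dt$. In particular,
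\begin{equation}\label{eq:liou}
\text{flux}\{\text{orbits spending time at least $t_1$ in $A$ before time $t_2$}\}\le e^{2\pi t_2}|A|/t_1 .
\end{equation}

\begin{theorem}[Planar version of Theorem \ref{thm:main}]\label{thm:planar}
Let $\widetilde G$ be a field, possibly depending on $\omega$, such that $\widetilde G-G$ is smooth and bounded by $v^{-300}$ on $\Omega$. Let $\mathcal D$ be the diameter of the union of the $\widetilde G$-orbits issuing from $0$. Then $\kappa v^{-17}\mathcal D$ converges in distribution to an exponential variable of mean $1$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main} from Theorem \ref{thm:planar}]
Project the sphere conformally to $\C$ so that the chosen star goes to $0$ and area has density $(1+\pi|x|^2/n)^{-2}$. The ascending curves of $U$ become, up to a time change, the orbits of
\[
\widetilde G(x)=\sum_z\frac{x-z}{|x-z|^2}-\frac{\pi x}{1+\pi|x|^2/n};
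\]
see \cite[Section 3]{HPZ}. Take $R=(\log n)^{10}$. Distances in $D(0,R)$ are distorted by a factor $1+o(1)$. With probability tending to one, the stars in this disc can be coupled to equal $\omega$, and their number $N$ is at most $R^3$.

Generate the other stars as the first $n-N$ terms of an independent i.i.d.\ sequence $z_i$ outside the disc, and put $g(x)=\sum_{i\le n}(x-z_i)^{-1}$. Then $g$ is independent of $\omega$. With high probability the $N$ extra terms have $|z_i|\ge n^{1/3}$, and then $|\widetilde G-G|\le n^{-1/4}$ on $D(0,R/2)$.

The sum $g(0)$ has bounded isotropic terms, with total second moment $(\pi+o(1))\log n$. So $v=|g(0)|$ satisfies $v^2/(\pi\log n)\to\mathcal E_1$ in distribution. For $j\ge1$, the $j$th Taylor coefficient of $g$ has second moment $O(R^{-2j})$. Hence $\E\sup_{D(0,R/2)}|g-g(0)|=O(1)$. Now condition on $g$, rotate so that $g(0)=v$, and apply Theorem~\ref{thm:planar}. The constant in the limit is $\pi^{17/2}/\kappa$.
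\end{proof}

\section{Orbits in a strong field}\label{sec:orbits}

Fix $m=1000$, $J=4m+2$, $\beta=1/(100(J+5))$ and $M=\lceil300/\beta\rceil$. Put
\[
\ell_j=\lceil v^\beta\rceil^{j},\qquad \Lambda=\ell_{J+2},\qquad w=v^{-1/4},\qquad L=\log^4v,\qquad T=\tfrac1{100}\log v .
\]
Note that $\ell_{J+4}\le v^{1/100}$. We call $\Re x$ the \emph{abscissa} and $\Im x$ the \emph{height} of $x$. A configuration is \emph{good} if the following hold.
\begin{enumerate}
\item[(i)] For $|x|\le2v^{18}$, the disc $D(x,1)$ contains at most $L$ stars, and removing their terms from $G(x)$ leaves a vector within distance $L$ of $v$.
\item[(ii)] Every axis-parallel rectangle of width $v^{1/50}$ and height $v^{-1/5}$ contains at most $m$ stars.
\item[(iii)] In every square of the grid of mesh $v^{\beta/2}$ inside $D(0,R)$, the number of stars differs from $v^\beta$ by at most $v^\beta/\log v$.
\end{enumerate}

The configuration $\omega$ is good with probability $1-O(v^{-100})$. Indeed, Poisson tails and a union bound give (ii) and (iii), and show that all unit discs contain at most $\log^2v$ stars. The stars outside $D(x,1)$ contribute terms bounded by $1$ to $G(x)$, with total mean $\pi x+O(1)$ and variance $O(\log v)$. Bernstein's inequality bounds the deviation by $\log^2v$ at all integer points. Moving to other $x$ costs $O(\log^3v)$.

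A configuration is \emph{tame} if it is obtained from a good one by adding at most $2M+3$ stars. In the rest of this section the configuration is tame, and $d(x)$ denotes the distance to the nearest star. By (i), (ii) and Cauchy's estimates, for $p\in\Omega$ and $|x-p|\le w/4$,
\begin{equation}\label{eq:local}
f(x)=v+\pi\bar p+\sum_{|z-p|\le w}\frac1{x-z}+h_p(x),\qquad |h_p^{(i)}(x)|\le C_iLw^{-i-1},
\end{equation}
where the sum has $O(1)$ terms. In particular, $|\nabla^iG|=O(v^{i+1})$ wherever $d\ge c/v$. Also,
\begin{equation}\label{eq:clear}
|G-v|\le v^{0.26},\qquad |\nabla G|\le v^{0.52}\qquad\text{wherever } d\ge w/4 .
\end{equation}
In the region \eqref{eq:clear}, orbits are graphs of slope $O(v^{-0.74})$ and curvature $O(v^{-0.48})$. Over a horizontal distance $O(v^{1/100})$, the derivative of the final height with respect to the initial height is $1+o(1)$.

\subsection{Shape and stability}

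\begin{lemma}\label{lem:shape}
Let $\gamma$ be an orbit in $\Omega$ with $d(\gamma_0)\ge1/v$. Then $d(\gamma_t)\ge c/v$ for $t\ge0$. Moreover, for $t'>t\ge0$,
\[
\Re(\gamma_{t'}-\gamma_t)\ge-C/v,\qquad |\Im(\gamma_{t'}-\gamma_t)|\le L^2\bigl(1+|\Re(\gamma_{t'}-\gamma_t)|\bigr)/v .
\]
The last two bounds hold for any starting point.
\end{lemma}

\begin{proof}
By \eqref{eq:local}, $|G-v|\le v/4$ outside the discs of radius $C_1/v$ about the stars, for some $C_1\ge1$. Whenever the tenfold dilates of two discs meet, replace the two by a disc of comparable radius containing both. By (ii), this ends with discs of radius $O(1/v)$, each containing $O(1)$ stars. Call them \emph{obstacles}.

Outside the obstacles, an orbit moves to the right with slope at most $1/2$. A \emph{visit} to an obstacle lasts from the first contact until the orbit passes the abscissa of its rightmost point. It takes place within the threefold dilate. Between visits to two obstacles, the orbit advances by more than the sum of their diameters. So no obstacle is visited twice, and the abscissa never decreases by more than $C/v$.

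Outside the obstacles the slope is $O\bigl((L+\sum_{|z-x|\le1}|x-z|^{-1})/v\bigr)$. Each of the $O(L)$ nearby stars per unit length therefore changes the height by $O(v^{-1}\log v)$. This gives the bound on heights.

During a visit, $u(x)=\sum\log(v|x-z|)+\text{const}+O(1)$, where the sum is over the stars of the obstacle. Each term is bounded above, and is nonnegative at the start of the visit. Since $u$ increases, each term stays bounded below.
\end{proof}

The next lemma has no restriction on time. The reason is that errors, when measured in flux, decay.

\begin{lemma}\label{lem:stable}
Let $\gamma$ be an orbit segment in $\Omega$ on which $d\ge c/v$ and $|G|\ge v^{-26}$. Let $\delta\le v^{-100}$, and suppose that $|G'-G|\le\delta$ within distance $v^{-2}$ of $\gamma$. Then a $G'$-orbit started within $\delta$ of $\gamma_0$ follows the whole segment within distance $v^{30}\delta$, after a time change with derivative $1+o(1)$.
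\end{lemma}

\begin{proof}
Put $V=G(\gamma_t)$, $A=\nabla G(\gamma_t)$ and $N=iV/|V|^2$. Then $V\times N=1$, $|N|\le v^{26}$ and $|N'|\le Cv^2|N|$. Write the new orbit as $\gamma_t+\psi N(t)$, where $t$ and $\psi$ are functions of its own time. Initially $\psi=O(v\delta)$. The equation of motion is
\[
\dot t\,(V+\psi N')+\dot\psi N=V+\psi AN+O(\delta+v^{55}\psi^2).
\]
As long as $|\psi|\le v^{-90}$, the component along $V$ gives $\dot t=1+O(v^{-30})$. Differentiating $V\times N=1$ gives
\[
V\times AN-V\times N'=V\times AN+AV\times N=\operatorname{tr}A=-2\pi .
\]
Taking the cross product of $V$ with the equation of motion, we obtain $\dot\psi=-(2\pi+o(1))\psi+O(v\delta)$. Hence $\psi=O(v\delta)$ at all times.
\end{proof}

\subsection{Where an orbit can be slow}

For a constant $K$, define the \emph{slow set}
\[
S_K=\bigl\{x:\ d(x)\ge1/(Kv),\quad |G(x)|\le K,\quad |f'(x)|\le K,\quad |G(x)|\,|f''(x)|\le K\bigr\}.
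\]

\begin{lemma}\label{lem:slow}
There is a constant $K$ with the following property. If an orbit as in Lemma~\ref{lem:shape} advances by at most $3\Lambda$ while $|G|\ge v^{-26}$, then it spends time at most $T$ outside $S_K$.
\end{lemma}

\begin{proof}
The time outside obstacles is $o(1)$, and by (ii) there are $O(1)$ visits. During a visit $u$ increases by $O(1)$, so the time with $|G|\ge1$ is $O(1)$.

Fix an obstacle, with center $p$. In \eqref{eq:local}, replace $h_p$ by its Taylor polynomial of degree $100$, perturbed if necessary so that its degree is exactly $100$. This gives a rational function $\hat f$ of bounded degree $D\ge2$. Within distance $O(1/v)$ of $p$, it agrees with $f$ up to $v^{-70}$, together with two derivatives.

Let $\hat G=\overline{\hat f}-\pi x=\nabla\hat u$. The zeros of $\hat G$ are fixed points of $\overline{\hat f}/\pi$, whose second iterate is rational of degree $D^2$. So there are at most $D^2+1$ of them.

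Let $x_0\notin S_K$ be a point of the visit with $e=|G(x_0)|\le1$. Put $h=\hat f-\pi\bar x_0$, so that $|h(x_0)|\sim e$. Let $\rho$ be the distance from $x_0$ to the nearest zero of $h$. The poles are at distance at least $c/v$, and $|h|\ge v/2$ at points at distance $O(1/v)$ outside the obstacle. Writing $h$ as a product over its zeros and poles, we see that $\rho=o(1/v)$. The same product gives
\[
|h'(x_0)|\le Ce/\rho,\qquad |h''(x_0)|\le Ce/\rho^2,\qquad |h|\le Ce\ \text{ on }D(x_0,3\rho).
\]
It also gives $|h|\ge ce$ on a circle about $x_0$, of radius between $2\rho$ and $3\rho$, chosen away from the zeros.

Since $x_0\notin S_K$, we get $\rho\le Ce/\sqrt K$ when $K$ is large. So the term $\pi\overline{(x-x_0)}$ does not change the winding number of $h$ on that circle, and $\hat G$ has a zero $x_1$ inside. Thus
\[
|\hat u(x_0)-\hat u(x_1)|\le Ce\rho\le Ce^2/\sqrt K .
\]
Along the orbit, $\hat u$ increases at rate at least $|G|^2/2$, and $\hat u$ has $O(1)$ critical values. Hence the time spent outside $S_K$ with $|G|$ in a given dyadic interval below $1$ is $O(K^{-1/2})$. There are $O(\log v)$ such intervals, so the lemma holds for large $K$.
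\end{proof}

We fix this $K$, taking $K\ge10$.

\begin{lemma}\label{lem:witness}
For each constant $K'$ there is $c>0$ with the following property. If $x\in S_{K'}\cap\Omega$, there are two stars $z_i$ for which the numbers $u_i=1/(x-z_i)$ and their differences have modulus at least $cv$. If also $|f''(x)|\le cv^3$, there are three such stars.
\end{lemma}

\begin{proof}
By \eqref{eq:local}, the boundedly many bounded numbers $U_z=1/(v(x-z))$, for $|z-x|\le w$, satisfy
\[
\sum U_z=-1+o(1),\qquad \sum U_z^2=o(1),\qquad 2\sum U_z^3=v^{-3}f''(x)+o(1).
\]
A finite family with sum $-1$ and sum of squares $0$ takes at least two distinct nonzero values. Suppose that it takes exactly two, $U$ and $U'$, with multiplicities $n_1$ and $n_2$. Then its sum of cubes is $n_1U^2(U-U')\ne0$. Both claims follow by compactness.
\end{proof}

\section{Rings of stars}\label{sec:ring}

Fix a center $p=k+is$, where $k$ is an integer with $v^{1/10}\le k\le v^{17}\log v$ and $|s|\le v^{17}$. Fix also a \emph{level} $2\le j\le J+3$ and a number $r\in\{0,1,2,3\}$. The \emph{interior} is $D(p,2\ell_{j-1})$, and the \emph{exterior} is the complement of $D(p,\ell_{j+1}/2)$. The \emph{inner} and \emph{outer gates} are the vertical lines at abscissas $k-\ell_{j-1}$ and $k-\ell_{j+1}$.

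Let $\eta>0$ be a small constant depending on $M$. Take random polynomials
\[
A(t)=1+a_1t+\dots+a_Mt^M,\qquad B(t)=b_0+b_1t+\dots+b_{M-1}t^{M-1}
\]
with independent coefficients, where $b_0$ is uniform in $[1,1+\eta]$ and the others are uniform in $D(0,\eta)$. We call $(\omega,A,B)$ the \emph{base}, and say that it is good if $\omega$ is.

For an $r$-tuple $\zeta$ of interior points, let $A_\zeta$ be the Taylor polynomial of degree $M$ of
\[
A(t)\Big/\prod_{i\le r}\bigl(1-t(\zeta_i-p)/\ell_j\bigr).
\]
The map $A\mapsto A_\zeta$ is affine and within $O(v^{-\beta})$ of the identity. For $\theta\in[0,1]$, the \emph{ring} is the set of zeros of
\[
P(x)=t^{2M}A_\zeta(1/t)+e^{i\theta}B(t),\qquad t=(x-p)/\ell_j .
\]
They are close to the solutions of $t^{2M}=-e^{i\theta}$. So they are at distance at least $c\ell_j$ from each other and from the horizontal line through $p$.

Let $\omega(\zeta,\theta)$ be the union of $\omega$, $\zeta$ and the ring. For a given base, we call these configurations the \emph{members}. Let $G_*$ be the field of $\omega$ together with the ring obtained by using $A$ in place of $A_\zeta$ and $\theta=0$. The \emph{frozen field} is $G_*$ plus the force of $\zeta$.

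\begin{lemma}\label{lem:screen}
In the exterior, the fields of any two members differ by at most $v^{-200}$. In the interior, the field of $\omega(\zeta,\theta)$ and the frozen field differ by at most $v^{-200}$, together with two derivatives.
\end{lemma}

\begin{proof}
The added stars contribute to $f$ the logarithmic derivative of $P(x)\prod(x-\zeta_i)$. For large $t$, this polynomial is a constant times $t^{2M+r}(A(1/t)+O(|t|^{-M-1}))$. For small $t$, we have $P=e^{i\theta}(B(t)+O(|t|^M))$, and the factor $e^{i\theta}$ does not affect the logarithmic derivative. The claims follow from Cauchy's estimates, since $\beta M\ge300$.
\end{proof}

The next lemma turns a deterministic inequality for each base into an estimate for the Poisson process.

\begin{lemma}\label{lem:compare}
Let $0\le F(\zeta,\omega)\le1$ and $0\le H(\omega)\le v^5$ be measurable. Suppose that, for every good base and each of its members $\omega'$,
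\[
\int\!\!\int_0^1F\bigl(\zeta,\omega(\zeta,\theta)\bigr)\,d\theta\,d\zeta\le H(\omega').
\]
Then, with the sum running over $r$-tuples of distinct interior stars,
\[
\E\sum_\zeta F(\zeta,\omega)\le(1+o(1))\,\E H(\omega)+O(v^{-90}).
\]
The same holds with both inequalities reversed.
\end{lemma}

\begin{proof}
The Mecke formula \cite[Theorem 4.4]{LP} states that
\[
\E\sum_\zeta F(\zeta,\omega)=\int\E F(\zeta,\omega\cup\zeta)\,d\zeta .
\]
It also shows that adding an independent tuple with density $\varphi$ multiplies the law of $\omega$ by the sum of $\varphi$ over all tuples of stars.

Fix $\zeta$ and let $\theta$ be uniform. In the coordinate $t$, the density of the randomly ordered ring is the density of the coefficients of $P$, times $\prod_{i<i'}|t_i-t_{i'}|^2/(2M)!$. This function is bounded, compactly supported and Riemann integrable, uniformly in $\zeta$. On configurations satisfying (iii) with twice the tolerance, its sum over tuples is a Riemann sum of mesh $o(1)$, and equals $1+o(1)$. That condition fails with probability $O(v^{-100})$, with or without the added stars. Therefore
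\[
\E F(\zeta,\omega\cup\zeta)=(1+o(1))\,\E F\bigl(\zeta,\omega(\zeta,\theta)\bigr)+O(v^{-100}).
\]
For the same reason, if $\zeta'$ is uniform in $D(p,\ell_1)^r$, then
\[
\E H(\omega(\zeta',\theta))=(1+o(1))\,\E H(\omega)+O(v^{-95}).
\]
Integrate the first relation over $\zeta$, and apply the hypothesis with $\omega'=\omega(\zeta',\theta)$.
\end{proof}

Although $\theta$ has almost no effect on the interior and exterior fields, it displaces the orbits that pass from one region to the other.

\begin{lemma}\label{lem:turn}
Let the base be good, and let $|y-s|\le1$. Suppose that $\omega$ has no star in the rectangle
\[
\ell_{j-1}/2\le k-\Re x\le2\ell_{j+1},\qquad |\Im x-y|\le w/2 .
\]
Suppose also that $|\Re\zeta_i-k|\le2$ and $|\Im\zeta_i-y|\le2w$ for all $i$. Start an orbit of $\omega(\zeta,\theta)$ on the outer gate at height $y$, and let $y(\zeta,\theta)$ be its height at the inner gate. Then
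\[
\partial_\theta y(\zeta,\theta)=-(1+o(1))/v .
\]
Deleting $\zeta$, or replacing $A_\zeta$ by $A$, changes $y(\zeta,\theta)$ by $O(v^{-1-\beta})$.
\end{lemma}

\begin{proof}
The orbit is a graph in the region \eqref{eq:clear}. By the variational equation, an infinitesimal change $\delta G$ of the field changes its final height by
\[
\frac1v\int\Im\delta G\,d\Re x+O(v^{-1.4})\int|\delta G|\,d\Re x .
\]
We have $\partial_\theta f=i\chi'$, where $\chi=e^{i\theta}B/P$. The function $\chi$ is $o(1)$ at the outer gate and $1+o(1)$ at the inner gate, and $\int|\chi'|=O(1)$ along the orbit. This gives the derivative.

Replacing $A_\zeta$ by $A$ changes the field by $O(v^{-\beta})$ in $L^1$ along the orbit. At distance $\rho$, the force of $\zeta$ has size $O(1/\rho)$ and vertical component $O(w/\rho^2)$. These two bounds give the last claim.
\end{proof}

\section{The flux absorbed by a pair of stars}\label{sec:pair}

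Let $G_*$ be a tame field with no star within distance $w/2$ of the segment $[z-2\ell_1,z+2]$, where $|\Re z-k|\le2$. Add the two stars $z\pm b$, and let $G$ be the resulting field. Consider the orbits that cross the abscissa $k-\ell_1$ at a height within $w/8$ of $\Im z$. We call this segment the gate.

Such an orbit \emph{lingers} if it spends time at least $T/2$ in $S_{2K}\cap D(z,w/4)$. It is \emph{captured} if, in addition, $|G|$ reaches $v^{-10}$ along it, and $\nabla G\preceq-v^{-1/2}I$ at the first point where this happens. Let $\Phi^+(b)$ and $\Phi^-(b)$ be the fluxes through the gate of the lingering and of the captured orbits.

\begin{prop}\label{prop:pair}
We have $0<\cV<\infty$. Uniformly in $G_*$ and $z$,
\[
\int_\C\Phi^\pm(b)\,db=\bigl(\kappa/2+o(1)\bigr)v^{-16}.
\]
Every lingering orbit crosses the gate within $o(1/v)$ of the $G_*$-orbit through $z$.
\end{prop}

\begin{proof}
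\emph{The scaling.} Suppose that $x\in S_{2K}\cap D(z,w/4)$. The equations in the proof of Lemma~\ref{lem:witness} have two terms, and force
\[
vb=\pm i+o(1),\qquad v(x-z)=-1+o(1).
\]
The two signs describe the same pairs, so take $vb\to i$. In the coordinate $X=v(x-z)$, the function $\overline G/v$ converges to
\begin{equation}\label{eq:outer}
1+\frac1{X-i}+\frac1{X+i}=\frac{(X+1)^2}{X^2+1}.
\end{equation}
Hence $f'$ has a unique zero $x_*(b)$ near $z-1/v$. It satisfies $f''(x_*)\sim v^3$ and $x_*'(b)=O(1)$, and $\partial_bf(x_*)\sim-iv^2$. Put
\[
x=x_*+2\pi v^{-3}\xi,\qquad \lambda=v^3G(x_*)/(2\pi^2),
\]
and multiply time by $\pi$. The flow converges to \eqref{eq:model}, smoothly on bounded sets of $(\xi,\lambda)$.

By the definition of $S_{2K}$, lingering requires $|\lambda|\le C$ and takes place in $\{|\xi|\le C\}$. We may take $C\ge1$. On this range $b\mapsto\lambda$ is a diffeomorphism, with
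\begin{equation}\label{eq:jac}
db=(1+o(1))\,4\pi^4v^{-10}\,d\lambda .
\end{equation}
One unit of flux in the new coordinates equals $4\pi^3v^{-6}$ in the old ones.

\emph{The three approaches.} For suitable constants $\rho_0$ and $\eta_0$, the equation on the annulus $\rho_0\le|\xi|\le\eta_0v^2$ is $\dot\xi=\bar\xi^2(1+e)$ with $|e|\le1/10$. For $e=0$ and $\xi=\rho e^{i\alpha}$, it reads
\[
\dot\rho=\rho^2\cos3\alpha,\qquad \dot\alpha=-\rho\sin3\alpha .
\]
So, also with the error $e$, an orbit with $\cos3\alpha\ge-1/2$ reaches $\cos3\alpha\ge1/2$ while $\rho$ changes by a bounded factor. It then moves outward through the whole annulus. If it started at a radius $\rho_1\gg\rho_0$, its potential is by then too high for it ever to reach $\{|\xi|\le\rho_0\}$.

Hence a lingering orbit crosses the circle $|\xi|=\rho_1$ on one of the three arcs where $\cos3\alpha\le-1/2$. Their centers are $\alpha=\pi$ and $\alpha=\pm\pi/3$. Followed backward, any orbit through such an arc stays in its sector and crosses the annulus in time $O(1/\rho_1)$. In the coordinate $X$ it converges to the separatrix of \eqref{eq:outer} that enters $-1$ in that sector.

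For $\alpha=\pi$ this separatrix is the half-line $(-\infty,-1)$. The other two come from the stars $\pm i$. Indeed, \eqref{eq:outer} has no other zero, so otherwise one of them would come from the far left. With the half-line and a vertical segment, it would then bound a region having positive inflow, no outflow and no sinks, which is impossible.

So the lingering orbits from the gate use the arc about $\alpha=\pi$. Every point of that arc is reached from the gate in time $O(1/\rho_1)+o(1)$, at speed at least $cv^{-3}$. The fluxes at the gate and at the arc therefore agree up to a factor $1+O(1/\rho_1)+o(1)$.

\emph{The limit.} Equation \eqref{eq:model} is a gradient flow of divergence $-2$, with eigenvalues $-1\pm2|\xi|$ at a zero. For almost every $\lambda$ its zeros are nondegenerate. Then almost every orbit either escapes or converges to a sink. Sinks exist only if $|\lambda|\le3/4$.

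If the limiting orbit from a point of the arc escapes, the true orbit does not linger for large $v$. If it converges to a sink, the true orbit is captured for large $v$. By Liouville's theorem, the flux of bounded orbits through the three arcs is twice the area that they occupy in $D(0,\rho_1)$. The symmetry $(\xi,\lambda)\mapsto e^{2\pi i/3}(\xi,\lambda)$ permutes the arcs. So, by dominated convergence and \eqref{eq:jac}, and counting both signs of $b$,
\[
v^{16}\int\Phi^\pm\,db=\bigl(1+O(1/\rho_1)+o(1)\bigr)\cdot2\cdot4\pi^4\cdot4\pi^3\cdot\tfrac23\cV_{\rho_1},
\]
where $\cV_{\rho_1}$ is the part of $\cV$ with $|\xi_0|\le\rho_1$. This is finite. It is positive because $\xi=0$ is a sink for $\lambda=0$. The left side does not depend on $\rho_1$, so letting $\rho_1\to\infty$ proves both $\cV<\infty$ and the formula.

\emph{The position at the gate.} Let $\Delta(t)$ be the height difference between a lingering orbit and the $G_*$-orbit through $z$, at horizontal distance $t$ to the left of $z$. For fixed large $t_0$, convergence to the half-line gives $\Delta(t_0/v)=o(1/v)$. Further to the left, \eqref{eq:clear} gives
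\[
|\Delta'|\le C\,\frac{|\Delta|+1/v}{vt^2}+\frac{v^{-1.7}}t+v^{-0.4}|\Delta| .
\]
By Gronwall's inequality, $|\Delta|\le(C/t_0+o(1))/v$ at the gate. Now let $t_0\to\infty$.
\end{proof}

\section{The length of one orbit}\label{sec:rate}

Let $Y^0$ and $Y^\pm$ be the orbits started at $1/v$ and $(-2\pm i)/v$, and let $Y$ be any one of them. For $v^{-25}\le\eps\le v^{-24}$, we \emph{stop} $Y$ at the first time $\sigma$ when $|G(Y_\sigma)|\le\eps$. If $D(0,w)$ contains a second star, we set $\sigma=0$. We say that $Y$ is \emph{trapped} if $\nabla G(Y_\sigma)\preceq-v^{-2/3}I$. Let $Q_\eps(k)$ be the probability that $Y$ reaches abscissa $k$ before $\sigma$.

With probability $1-O(v^{-0.15})$, the origin is the only star in $[-1,2v^{1/10}]\times[-w,w]$. Near the origin, the rescaled field $G(X/v)/v$ then converges to $1+1/\bar X$. So $Y^0$ issues from the origin, $Y^+$ and $Y^-$ pass above and below it, and none of them stops before abscissa $v^{1/10}+2$.

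\begin{prop}\label{prop:rate}
Let $E_k$ be the event that $k\le\Re Y_\sigma<k+1$. Uniformly in $\eps$ and in integers $v^{1/10}\le k\le v^{17}\log v$,
\begin{align*}
\P(E_k)&\le\kappa v^{-17}\bigl(Q_{\eps/2}(k-\Lambda)+o(1)\bigr),\\
\P(E_k,\ Y\text{ is trapped})&\ge\kappa v^{-17}\bigl(Q_{2\eps}(k-\Lambda)-o(1)\bigr).
\end{align*}
\end{prop}

Suppose that $Y$ reaches abscissa $k-\Lambda$ before $\sigma$, first doing so at height $y$. Define the \emph{strip} and the \emph{core} to be
\[
\{|\Re x-k|\le\Lambda,\ |\Im x-y|\le w\}\qquad\text{and}\qquad\{|\Re x-k|\le\Lambda,\ |\Im x-y|\le v^{-0.98}\}.
\]
If $Y$ stops earlier, both are empty. Their areas are $O(v^{-0.24})$ and $O(v^{-0.97})$. By Lemma~\ref{lem:shape}, $Y$ stays in the core over this range of abscissas.

We always apply Lemma~\ref{lem:compare} in the same way. We include in $F$ the indicator of $|y-s|\le1/2$, and at the end we integrate over $s$. Suppose that, in one member, $Y$ reaches the outer gate unstopped. By Lemmas~\ref{lem:screen} and~\ref{lem:stable}, in every other member it follows the same path within $v^{-170}$, with $|G|>\eps/2$. So we may include in $H$ the indicator that $Y$ gets this far at a height within $1/2+v^{-1/2}$ of $s$. The integral of this indicator over $s$ is at most $1+o(1)$. The additive errors total $O(v^{-70})$.

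\subsection{Stars near the orbit}

\begin{lemma}\label{lem:crude}
We have
\begin{align}
\P(\text{the strip contains a star})&=O(v^{-0.24}),\label{eq:one}\\
\P(\text{the core has a star of abscissa in $[k,k+1)$ and the strip has another})&=O(v^{-1.22}),\label{eq:two}\\
\E\bigl[\,|S_K\cap\text{core}|\,;\ \text{the strip contains at least three stars}\bigr]&=O(v^{-17.21}).\label{eq:three}
\end{align}
These bounds persist if $\eps$, $K$ and the heights of the strip and core are multiplied by constants.
\end{lemma}

\begin{proof}
Use level $J+3$, whose interior contains the strip. For a given base, Lemma~\ref{lem:shape} shows that the strips of all members lie in one rectangle of twice their height, and likewise for the cores. Lemma~\ref{lem:compare} with $r=1$ and $r=2$ gives \eqref{eq:one} and \eqref{eq:two}.

For \eqref{eq:three} take $r=3$. By Lemma~\ref{lem:witness}, each $x\in S_K$ in the core has a triple $\zeta$ of stars in the strip of one of the two kinds below. Let $F$ be the area of the set of such $x$ for which $\zeta$ is such a triple. Fix the base and $x$. By Lemma~\ref{lem:screen}, the conditions at $x$ hold for the frozen field with doubled constants. They therefore restrict the power sums of the numbers $u_i=1/(x-\zeta_i)$. Note that $d\zeta_i=|u_i|^{-4}du_i$.

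In the first kind, $|f''(x)|>cv^3$. Then $u_1$, $u_2$ and $u_1-u_2$ have modulus at least $cv$, and $\zeta_3$ is any other star of the strip. Given $\zeta_3$, the sum $u_1+u_2$ lies in a fixed disc of radius $O(v^{-3})$, and $u_1^2+u_2^2$ lies in a fixed disc of radius $O(1)$. The map to these two sums is at most two-to-one, with real Jacobian at least $cv^2$. So the volume of such triples is
\[
O(v^{-8}\cdot v^{-2}\cdot v^{-6}\cdot v^{-0.24})=O(v^{-16.24}).
\]

In the second kind, $|f''(x)|\le cv^3$, and all three $u_i$ and their differences have modulus at least $cv$. The permitted values of $(G,f',f'')$ have volume $O(\log v)$. The map to the first three power sums is at most six-to-one, with Jacobian at least $cv^6$. So these triples have volume $O(v^{-18}\log v)$. Integrating over $x$ in the core proves \eqref{eq:three}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rate}}

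\begin{proof}
We may assume that $\omega$ is good. On $E_k$, call the stop \emph{simple} if the strip contains exactly two stars, and $Y$ spends time at least $T$ in the part of $S_K$ inside the strip before $\sigma$. By Lemma~\ref{lem:witness}, the two stars are then within $O(1/v)$ of each other, and hence of $Y_\sigma$.

\emph{Stops that are not simple.} Call a level $j$ \emph{clear} if the strip has no star with $\ell_{j-1}/2\le k-\Re x\le2\ell_{j+1}$. The strip has at most $m$ stars, and each spoils at most three levels. So some level $2\le j\le J$ is clear. We treat each $j$ separately, using Lemma~\ref{lem:compare} with $r=0$.

Fix a good base for which the event under consideration occurs in some member. Apply Lemma~\ref{lem:turn} to the height at which $Y$ crosses the outer gate in that member, and call the resulting function $y(\theta)$. In the member $\theta$, the orbit $Y$ crosses the inner gate within $O(v^{-170})$ of $y(\theta)$. By Lemmas~\ref{lem:screen} and~\ref{lem:stable}, the frozen orbit from $y(\theta)$ follows $Y$ within $v^{-130}$ until $\sigma$. Moreover, $d\theta$ is $1+o(1)$ times the element of flux through the inner gate. So we can bound the measure of a set of $\theta$ by using \eqref{eq:liou} in the frozen field.

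Suppose first that $Y$ spends time less than $T$ in $S_K$ between the inner gate and $\sigma$. By Lemma~\ref{lem:slow}, the frozen orbit reaches $\{|G|\le2\eps\}$ within time $3T$. It then stays in $\{|G|\le3\eps\}$ for a time $cv^{-2}$, since $|\nabla G|=O(v^2)$. So we may take
\[
H=v^3\,\bigl|\{x\in D(p,3):|G(x)|\le4\eps\}\bigr| .
\]
Conditioning on all stars but one in $D(x,v)$ shows that $\P(|G(x)|\le4\eps)=O(v^2\eps^2)$. After integration over $s$, this case has probability $O(v^{22}\eps^2)=O(v^{-26})$.

Otherwise the strip contains at least three stars. By Lemma~\ref{lem:slow}, $Y$ spends time at least $1$ in $S_K$ within time $T+1$ of crossing the inner gate. Since $e^{2\pi T}<v^{0.065}$, we may take for $H$ the variable in \eqref{eq:three}, with enlarged constants, times $v^{0.07}$. This case has probability $O(v^{-17.14})$.

\emph{Simple stops.} Use level $2$ and $r=2$. Let $F$ indicate a simple stop on $E_k$ whose two stars are $\zeta=(z+b,z-b)$. Each such stop is counted twice, and $d\zeta=4\,dz\,db$. If $F=1$ for some member, then the strip contains no star of $\omega$, and Proposition~\ref{prop:pair} applies to $G_*$. As above, $F=1$ implies that the frozen orbit from $y(\zeta,\theta)$ lingers.

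By Lemma~\ref{lem:turn}, the range of $y(\zeta,\cdot)$ is, up to $o(1/v)$, an interval $I$ of length $1/v$ that does not depend on $\zeta$. Hence $\int F\,d\theta\le(1+o(1))\Phi^+(b)$. This integral vanishes unless the $G_*$-orbit through $z$ crosses the inner gate within $o(1/v)$ of $I$, and $\Re z$ is within $O(1/v)$ of $[k,k+1]$. By \eqref{eq:clear}, these $z$ have area $(1+o(1))/v$. Therefore
\[
\int\!\!\int F\,d\theta\,d\zeta\le(1+o(1))\,\frac4v\cdot\frac\kappa2v^{-16}=(2+o(1))\,\kappa v^{-17}.
\]
Lemma~\ref{lem:compare} now gives the upper bound.

\emph{The lower bound.} Keep level $2$ and $r=2$. Let $F$ indicate that $E_k$ holds, that $Y$ is trapped, and that $\zeta$ lists the stars of the strip. Consider the event that $Y$ reaches abscissa $k-\Lambda$ with $|G|>2\eps$, that $|y-s|\le1/2-v^{-1/2}$, and that the strip of doubled height has no star. Suppose that it holds in some member. Then in every member $Y$ reaches the outer gate unstopped.

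If the frozen orbit from $y(\zeta,\theta)$ is captured at a point $x_1$, then by Lemma~\ref{lem:stable} the orbit $Y$ arrives unstopped within $v^{-130}$ of $x_1$. On $D(x_1,v^{-4})$ we have $\nabla G\preceq-v^{-2/3}I$, because second derivatives of $G$ are $O(v^3)$. Orbits cannot leave this disc, and $|G|$ decays along them. So $Y$ stops there and is trapped.

Thus $\int F\,d\theta\ge(1-o(1))\Phi^-(b)$ for all $z$ in the set described above, apart from a boundary layer of relative area $o(1)$. So $\iint F\ge(2-o(1))\kappa v^{-17}$. The reversed form of Lemma~\ref{lem:compare}, together with \eqref{eq:one}, gives the lower bound.
\end{proof}

\begin{cor}\label{cor:exp}
Fix $t_0>0$. There is a deterministic choice of $\eps\in[v^{-25},v^{-24}]$ such that, for all $t\le t_0$, the probability that $Y^0$ stops before abscissa $tv^{17}/\kappa$ tends to $1-e^{-t}$. The probability that it stops there without being trapped tends to $0$.
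\end{cor}

\begin{proof}
The quantity $\kappa v^{-17}\sum_{k\le t_0v^{17}/\kappa}Q_\eps(k)$ is bounded and monotone in $\eps$. The permitted range contains order $\log v$ dyadic scales. So we can choose $\eps$ for which this quantity changes by $o(1)$ between $\eps/2$ and $2\eps$. Summing Proposition~\ref{prop:rate} then gives
\[
1-Q_\eps(k)=\kappa v^{-17}\sum_{i\le k}Q_\eps(i)+o(1),
\]
uniformly for $k\le t_0v^{17}/\kappa$. The right side also equals the probability of being trapped before abscissa $k$. Gronwall's inequality yields $Q_\eps(k)=\exp(-\kappa v^{-17}k)+o(1)$.
\end{proof}

\section{The cell follows one orbit: Proof of Theorem \ref{thm:planar}}\label{sec:merge}

The cell of the origin lies between $Y^-$ and $Y^+$. We show that these two orbits merge long before they stop. The flux between them behaves like a critical branching process: it decays, and it jumps by $2\pi$ whenever a star falls between them.

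Put $k_0=\lceil v^{1/10}\rceil$ and $k_1=\lceil v\log^2v\rceil$. By Proposition~\ref{prop:rate}, the probability that one of the three orbits stops before abscissa $k_1+2$ is $O(v^{-0.15})$. Fix a small $\eta>0$ and put $q=e^{-2\pi(1-\eta)/v}$. Let $N_k$ count the stars between $Y^-$ and $Y^+$, other than the origin, with abscissa in $[k,k+1)$. Define
\[
W_0=2,\qquad W_{k+1}=q(W_k+N_k).
\]
If $Y^+$ or $Y^-$ stops before abscissa $k+2$, set instead $N_k=0$ and $W_{k+1}=\infty$.

In a tame configuration, consider a vertical segment between $Y^-$ and $Y^+$, with abscissa in $[k-1,k]$, on which $d\ge v^{-1/2}$. We claim that
\begin{equation}\label{eq:gap}
\text{its length is at most }(1+o(1))\,2\pi W_k/v .
\end{equation}
Since the backward flow expands area, almost every orbit through the segment comes from a star between $Y^\pm$, or from the segment joining their starting points. That segment and the origin together supply flux at most $4\pi$. The speed is $(1+o(1))v$ wherever $d\ge v^{-1/2}$, and along an orbit this excludes only a fraction $o(1)$ of abscissas. So flux that travels a horizontal distance $t$ is multiplied by at most $(1+o(1))q^t$. This proves \eqref{eq:gap}.

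Such segments, of length up to $1$, exist below $Y^+$ at most abscissas unless $Y^-$ intervenes. So if $W_k\le\log^2v$, then by Lemma~\ref{lem:shape} the orbit $Y^-$ runs through the core of $Y^+$.

\begin{lemma}\label{lem:jump}
Let $k_0\le k\le k_1$, and let $h:[0,\infty]\to[0,1]$ vanish above $\log^2v$. Then
\begin{align*}
\E[h(W_k);N_k\ge1]&\le(1+o(1))\frac{2\pi}v\,\E[W_kh(W_k)]+v^{-1-\beta/2},\\
\E[h(W_k);N_k\ge2]&\le v^{-1-\beta/2}.
\end{align*}
\end{lemma}

\begin{proof}
We use the strip of $Y^+$. The second bound follows from \eqref{eq:two}. For the first, \eqref{eq:two} allows us to assume that the star $z$ counted by $N_k$ is the only star in the strip. Then $W_k$ equals $W'=q^{2\ell_3}W_{k-2\ell_3}$.

Apply Lemma~\ref{lem:compare} with level $2$ and $r=1$. Before the outer gate, the orbits of different members are within $v^{-170}$ of each other, and stay $c/v$ away from the stars. So they pass every star on the same side. Hence $W'$ is the same for all members, once the stopping threshold is lowered to $\eps/2$.

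Let $G_1$ be the field of $\omega(z,\theta)$ without the force of $z$. Let $\Gamma$ be the orbit through $z$ of $G_1+iv^{-0.4}$. Its curvature is $O(v^{-0.48})$. So the component of $(x-z)/|x-z|^2$ normal to $\Gamma$ is $O(v^{-0.48})$, and the full field crosses $\Gamma$ downward. Hence $Y^+$ can pass above $z$ only if it is above $\Gamma$ at the outer gate. The symmetric statement holds for $Y^-$.

Fix $\theta$, and replace $A_\zeta$ by $A$ in $G_1$, so that this field no longer depends on $z$. As in Lemma~\ref{lem:turn}, its orbit through $z$ is within $O(v^{-1-\beta})$ of $\Gamma$. So this orbit must cross the outer gate within $O(v^{-1-\beta})$ of the gap between $Y^\pm$. By \eqref{eq:gap} and \eqref{eq:clear}, the area of the possible $z$ is at most
\[
(1+o(1))\,2\pi W'/v+O(v^{-1-\beta}).
\]
Lemma~\ref{lem:compare} gives the claim with $W'$ on the right side. Finally, if $W'\le\log^2v$, then $W'=W_k$ unless an orbit stops or the strip contains a star. By \eqref{eq:one}, replacing $W'$ by $W_k$ costs $O(v^{-1.15}\log^2v)$.
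\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:planar}]
Fix a small $\mu>0$, and choose $\eta$ so that $(1+\eta)(1-e^{-\mu})<(1-\eta)\mu$. Define $\mu_{k_0}=\mu$ and
\[
\nu_k=\frac{2\pi}v(1+\eta)(1-e^{-\mu_k}),\qquad \mu_{k+1}=\frac{\mu_k-\nu_k}q .
\]
Since $(1-e^{-t})/t$ is decreasing, $\mu_{k+1}\ge(1+c/v)\mu_k$ for some $c=c(\mu)>0$. So $\mu_{k_1}$ exceeds every power of $v$.

Apply Lemma~\ref{lem:jump} with $h(t)=e^{-(\mu_k-\nu_k)t}$ for $t\le\log^2v$. On that range,
\[
h(t)\Bigl(1-(1+o(1))\frac{2\pi}v(1-e^{-\mu_k})\,t\Bigr)\ge e^{-\mu_kt},
\]
and beyond it $e^{-\mu_kt}$ is smaller than every power of $1/v$. Hence
\[
\E e^{-\mu_{k+1}W_{k+1}}\ge\E e^{-\mu_kW_k}-O(v^{-1-\beta/2})-\P(W_k<\infty=W_{k+1}).
\]
The errors sum to $o(1)$ over $k_0\le k<k_1$, and $W_{k_0}\le2$ with high probability. Therefore
\[
\P(W_{k_1}\le v^{-300})\ge e^{-2\mu}-o(1).
\]

Suppose that this event holds, that $\omega$ is good, and that $Y^0$ is trapped beyond abscissa $k_1+2$. By Lemma~\ref{lem:stable}, the $\widetilde G$-orbits from $(-2\pm i)/v$ follow $Y^\pm$ within $v^{-270}$. By \eqref{eq:gap}, they are joined near abscissa $k_1$ by a vertical segment of length at most $v^{-250}$. Together with this segment and the one joining their starting points, they bound a region containing the origin. An orbit of $\widetilde G$ can leave this region only through the short segment.

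The orbit $Y^0$ lies between $Y^\pm$, so it passes within $v^{-250}$ of that segment. By Lemma~\ref{lem:stable}, every $\widetilde G$-orbit through the segment follows $Y^0$ to within $v^{-200}$ of $Y^0_\sigma$. It then stays in $D(Y^0_\sigma,v^{-4})$ forever, because $\widetilde G$ points inward on the boundary of this disc. The $\widetilde G$-orbit through $1/v$ issues from the origin and makes the whole trip. By Lemma~\ref{lem:shape},
\[
\mathcal D=(1+o(1))\Re Y^0_\sigma .
\]

If instead $Y^0$ reaches abscissa $t_0v^{17}/\kappa$ unstopped, Lemma~\ref{lem:stable} gives $\kappa v^{-17}\mathcal D\ge t_0-o(1)$. Since $\mu$ and $t_0$ are arbitrary, Corollary~\ref{cor:exp} completes the proof.
\end{proof}

\section{Open problems}\label{sec:open}

\begin{enumerate}
\item How large is the largest cell diameter? Heuristically, a field of size $v$ has probability about $\exp(-v^2/(\pi\log n))$, and a filament of length $t$ in that field has probability about $\exp(-\kappa tv^{-17})$. This suggests the order $(\log n)^{18}$. Our errors are only polynomially small in $\log n$, so they do not reach this regime.
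\item Does the matching of Theorem~\ref{thm:match} keep the optimal order if equal colors also repel? In that model the backward flow has collisions, so \eqref{eq:qs} fails.
\item Does $\cV$ have a closed form?
\end{enumerate}

\end{document}
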